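# Finite-dimensional Chow motives beyond abelian type: hypergeometric motives and Dwork hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kimura–O'Sullivan conjecture for hypergeometric motives of every rank, and for every smooth hypersurface in $\mathbb P^m$ defined by at most $m+2$ monomials. This gives finite-dimensional Chow motives that are not of abelian type. We deduce Voevodsky's smash-nilpotence conjecture for all odd-dimensional smooth Dwork hypersurfaces and for Schoen's quintic, answering a question of Kahn.

## 1. Introduction

A Chow motive is *even* if some exterior power vanishes and *odd* if some symmetric power vanishes. It is *finite-dimensional* if it is the sum of an even and an odd motive. Kimura [Ki] and O'Sullivan conjectured that every Chow motive is finite-dimensional.

**Previous results.** The conjecture holds for motives of *abelian type*, those in the thick rigid tensor category generated by curves [Ki]. Further cases have been obtained by showing that particular motives are of abelian type. Examples are Fermat hypersurfaces [SK], special cubic fourfolds [La], and recently new families of K3 surfaces [HK, IC].

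Bini, Laterveer and Pacienza [BLP, §2.2] record that the conjecture is "still unknown for any motive not generated by curves". Kahn [Ka] makes the same observation for the transcendental motives of threefolds. He asks whether Voevodsky's conjecture can be proved for the quintic $\sum x_i^5=5\prod x_i$. I know of no later example outside abelian type.

**New results.** Let $X_{d,\psi}\subset\mathbb P^{d-1}$ be the Dwork hypersurface $\sum x_i^d=d\psi\prod x_i$. Let $\widetilde X$ be Schoen's quintic, the blow-up of $X_{5,1}$ at its 125 nodes.

**Theorem A.** *The following varieties have finite-dimensional Chow motive with $\mathbb Q$-coefficients:*

1. *every smooth hypersurface in $\mathbb P^m$, over any field, whose equation has at most $m+2$ monomials, and in particular every smooth $X_{d,\psi}$;*
2. *Schoen's quintic $\widetilde X$.*

**Theorem B.** *Over $\mathbb C$, the motives of $\widetilde X$ and of the very general $X_{d,\psi}$ with $d\ge5$ are finite-dimensional and not of abelian type.*

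**Corollary C.** *Let $X$ be an odd-dimensional variety from Theorem A.*

1. *Every numerically trivial cycle on $X$ is smash-nilpotent (Voevodsky's conjecture).*
2. *If $X$ is a hypersurface as in A(1) over a finite field, then $CH^j(X)_{\mathbb Q}=\mathbb Q$ for $0\le j\le\dim X$, and $K_i(X)_{\mathbb Q}=0$ for $i>0$ (the Beilinson and Parshin conjectures).*

These follow from a theorem on the rank $n$ hypergeometric motives $H_t$ defined in §3.

**Theorem D.** *For every $t\in\mathbb C^\times$ we have $\bigwedge^{n+1}(H_t[n-1])=0$, and $H_t$ lies in the thick triangulated category generated by finite-dimensional Chow motives. For $t\ne1$, $H_t$ is itself a finite-dimensional Chow motive.*

**Method.** Doran and Kerr [DK] prove cases of the Gross–Zagier conjecture by the following idea. The fibres of a Landau–Ginzburg pencil have inaccessible Chow groups, but the total space is rational. A cohomological relation on the total space therefore lifts to a relation of cycles, which then gives information about the fibres.

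We apply this idea to the fibre square of a hypergeometric family, whose relevant motive is mixed Tate (§4). It lets us identify the permutation action on $H_t^{\otimes N}$, up to a character, with a Springer action that comes from factoring periodic difference operators (§§5–6). For $N>n$, the sign representation is absent from that Springer action for a reason of linear algebra.

The construction in §5 is inspired by the rigid Hecke eigensheaves of [HNY, KY] and the loop-group factorizations of [LP]. The use of Springer theory follows Laumon's in the geometric Langlands program.

## 2. Conventions and quoted results

The ground field $k$ is $\overline{\mathbb Q}$ or $\mathbb C$, and the coefficient field is $E=\overline{\mathbb Q}$. Let $D(S)$ be the stable category of constructible motives over $S$, with unit $\mathbf 1$. It has the six operations, which commute with Betti realization. An object vanishes if all its geometric fibres vanish [CD, Ay]. For $a:X\to\operatorname{Spec}k$ put $M_c(X,K)=a_!K$.

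We use three further results.

**(F1)** [Bo] Chow motives form the heart of a bounded weight structure on $D(k)$. In particular, $\operatorname{Hom}(M,M'[i])=0$ for Chow motives $M,M'$ and $i>0$. For smooth $X$, $a_!\mathbf 1$ has weights $\le0$ and $a_*\mathbf 1$ has weights $\ge0$. Any full additive subcategory of Chow motives closed under summands is the heart of a bounded weight structure on the thick subcategory it generates.

**(F2)** [Ki] Finite-dimensional Chow motives are closed under sums, summands, tensor products and duals. Their homologically trivial endomorphisms are nilpotent, so such a motive vanishes if its realization does.

**(F3)** [Le] Mixed Tate motives over $\overline{\mathbb Q}$ carry a bounded $t$-structure. Betti realization is $t$-exact, and is faithful on the heart.

Let $\mathcal F\subset D(k)$ be the thick subcategory generated by finite-dimensional Chow motives. It is closed under tensor products. By (F1) and orthogonality,

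$$\text{a Chow motive lying in }\mathcal F\text{ is finite-dimensional.}\tag{1}$$

Call an object *elementary* if it is a shift of an invertible finite-dimensional Chow motive.

A *Kummer object* is a rank one summand of the direct image of $\mathbf 1$ under a finite abelian étale cover. On $\mathbb G_m$ these are the objects $L_\chi$, for $\chi\in\mathbb Q/\mathbb Z$. For a unit $f$ write $f^\chi=f^*L_\chi$. Up to isomorphism this is multiplicative in $f$, additive in $\chi$, and trivial for constant $f$. We have

$$M_c(\mathbb G_m,L_\chi)=0\qquad(\chi\ne0).\tag{2}$$

**Lemma 1.** *Let $j:U\to\overline U$ be the complement of a normal crossing divisor in a smooth variety. Let $K$ be a Kummer object with nontrivial monodromy around each boundary component. Then $j_!K\cong j_*K$. If $\overline U$ is proper, then $M_c(U,K)$ is a Chow motive.*

*Proof.* Étale locally, $K=\prod x_i^{\chi_i}$ with all $\chi_i\neq0$. So $j_!K$ is an isotypic summand of the direct image of $\mathbf 1$ under the finite map $(x_i)\mapsto(x_i^m)$, whose source is smooth. Verdier duality gives $j_!K\cong j_*K$. In the proper case, $M_c(U,K)$ therefore has weights both $\le0$ and $\ge0$. ∎

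Put $\Sigma_m=\{y\in\mathbb G_m^m:\sum y_i=1\}$ and $J(\rho_1,\dots,\rho_m)=M_c(\Sigma_m,\prod y_i^{\rho_i})$.

**Lemma 2.** *Every $J(\rho)$ lies in $\mathcal F$. If all $\rho_i\ne0$, it is elementary. If moreover $\sum\rho_i\ne0$, it is a Chow motive with realization in degree $m-1$.*

*Proof.* The object $J(\rho)$ is a summand of $M_c$ of the open torus stratum of a Fermat hypersurface. Fermat hypersurfaces are finite-dimensional [SK, Ki], so the first claim follows by localization and induction on the dimension.

Suppose all $\rho_i$ and their sum are nonzero. By Lemma 1, $J=J(\rho)$ is a Chow motive. By Artin vanishing its realization is concentrated in degree $m-1$, where it has dimension $|\chi(\Sigma_m)|=1$. Thus $J\otimes J^\vee=\mathbf 1\oplus R$, and $R=0$ by (1) and (F2).

Suppose instead that the $\rho_i$ are nonzero with sum zero. Identify $\Sigma_m$ with the complement of $\{\sum y_i=0\}$ in $\mathbb G_m^m/\mathbb G_m$. Then (2) gives $J(\rho)\cong J(\rho_1,\dots,\rho_{m-1})[-1]$. ∎

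## 3. Hypergeometric motives

Let $*$ denote $!$-convolution on $\mathbb G_m$, and let $\delta_c$ be the skyscraper at $c$. For $\alpha\ne\beta$ in $\mathbb Q/\mathbb Z$, let $h(\alpha,\beta)\in D(\mathbb G_m)$ be $w^\alpha(1-w)^{\beta-\alpha}$, extended by zero at $w=1$.

Fix $n\ge1$ and $n$-tuples $\alpha,\beta$ that are *disjoint*: $\alpha_i\ne\beta_j$ for all $i,j$. Following Katz [Kz1], define

$$H=H(\alpha,\beta)=h(\alpha_1,\beta_1)*\cdots*h(\alpha_n,\beta_n).$$

Thus $H=\pi_!K$, where

$$\pi=\prod w_i:(\mathbb G_m\setminus1)^n\to\mathbb G_m,\qquad K=\prod w_i^{\alpha_i}(1-w_i)^{\beta_i-\alpha_i}.$$

This object is defined over $\overline{\mathbb Q}$. Its fibre at $t\in\mathbb C^\times$ is $H_t\in D(\mathbb C)$.

**Lemma 3.**

1. *$\pi_!K\cong\pi_*K$. Hence the Verdier dual $\mathbb DH$ is $H(-\alpha,-\beta)(n)[2n]$.*
2. *The realization of $H[n]$ is a simple perverse sheaf. The realization of $H_t$ lies in degree $n-1$. It has dimension $n$ if $t\ne1$, and $n-1$ if $t=1$.*
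3. *$H_t$ is a Chow motive unless $t=1$ and $\sum\alpha_i=\sum\beta_i$. In that case $n\ge2$, and there is a triangle $H_1\to M_0\to J$ with $M_0,J$ Chow motives. Here $J$ is elementary with realization in degree $n-2$, and $M_0$ has realization of dimension $n-2$ in degree $n-1$.*

*Proof.* (1) The coordinate hyperplanes cut $\{\sum m_i=0\}\subset\mathbb R^n$ into cones generated by roots $e_i-e_j$. Triangulate this fan without adding rays. The result is smooth, because linearly independent roots of type $A$ extend to a lattice basis. It defines a smooth toric variety $V\supset\mathbb G_m^n$, to which $\pi$ extends as a proper map $V\to\mathbb G_m$. Each $w_i$ extends to a morphism $V\to\mathbb P^1$.

On a boundary orbit, $\pi$ and those $w_i$ that are not identically $0$ or $\infty$ are independent characters. On the open orbit, $\pi$ and any $n-1$ of the $w_i$ are independent. Hence the toric boundary and the divisors $w_i=1$ have normal crossings. They have relative normal crossings over $\mathbb G_m$ away from the point $o=(1,\dots,1)$.

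The monodromy of $K$ is $\alpha_i-\beta_j\neq0$ around the divisor of $e_i-e_j$, and $\beta_i-\alpha_i\neq0$ around $w_i=1$. Lemma 1 now gives (1).

(2) The realization of $H[n]$ is perverse, by (1) and because $\pi$ is affine. It is semisimple by the decomposition theorem, and lisse away from $1$. By Künneth, its twist by any rank one local system has one-dimensional total compactly supported cohomology.

A simple perverse sheaf on $\mathbb C^\times$ has positive Euler characteristic unless it is a shifted rank one local system. A summand of the latter kind would contribute two dimensions after a suitable twist. So the realization is simple.

The ranks follow by induction. Write $H=H'*h$, so that $H_t=M_c(\mathbb G_m,H'(w)\otimes h(t/w))$. Up to sign, the Euler characteristic is the sum of the drops in rank. This is $1+(n-1)$ for $t\ne1$, and $n-1$ for $t=1$. In particular the simple perverse sheaf is not punctual, so it is a sheaf placed in a single degree.

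(3) For $t\ne1$, apply Lemma 1 to the fibre $V_t$. If $n=1$, then $H_1=0$.

For $n\geq 2$, blow up $o$ in $V_1$. The divisors $w_i=1$ meet the exceptional $\mathbb P^{n-2}$ in $n$ hyperplanes in general position, so the boundary now has normal crossings. Put $\rho_i=\beta_i-\alpha_i$. The monodromy around the exceptional divisor is $\sum\rho_i$. If it is nonzero, Lemma 1 applies.

Otherwise $K$ extends over the open stratum $\Sigma_{n-1}$ of the exceptional divisor. Adding this stratum gives a Chow motive $M_0$, by Lemma 1, and the triangle with $J=J(\rho_1,\dots,\rho_{n-1})$. The realization of $M_0$ lies in degrees $n-2$ and $n-1$, and the same holds for $(-\alpha,-\beta)$. Poincaré duality excludes degree $n-2$. The dimension is then read off from the triangle. ∎

**Lemma 4.**

1. *Permuting the $\beta_i$ changes $H$ by tensoring with an elementary object.*
2. *For $\alpha\neq\beta$ in $\mathbb Q/\mathbb Z$, the object $h(\alpha,\beta)*h(\beta,\alpha)$ is an iterated extension of $\delta_1(-1)[-2]$, $L_\alpha[-1]$ and $L_\beta[-1]$, each occurring once.*

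*Proof.* (1) It suffices to treat $n=2$. Push forward $\prod x_i^{\alpha_i}y_i^{-\beta_i}$ from $\{x_1+y_1+x_2+y_2=1\}\subset\mathbb G_m^4$ along $x_1x_2/y_1y_2$.

Put $r_i=x_i+y_i$. The locus $r_i=0$ contributes zero, by scaling $(x_i,y_i)$ and using (2). On the rest, the coordinates $r_i$ and $w_i=-x_i/y_i$ identify the direct image with
$$H(\alpha,\beta)\otimes J(\alpha_1-\beta_1,\alpha_2-\beta_2).$$
Now exchange $y_1$ and $y_2$, and use Lemma 2.

(2) Put $t=w_1w_2$, $r=1-w_2$, $v=(w_2-t)/r$ and $\rho=\beta-\alpha$. The coefficient object is $t^\alpha v^\rho$, and $t=1-r(1+v)$. The domain is the complement of $\{r=0\}\sqcup\{r=1\}$ in
$$\{(v,r)\in\mathbb G_m\times\mathbb A^1:t\ne0\}.$$

Push forward $v^\rho$ along $t$ from this larger space. The locus $v=-1$ contributes $\delta_1(-1)[-2]$, and its complement contributes $\mathbf 1[-1]$. The removed loci $r=0$ and $r=1$ contribute $0$ and $L_\rho$. Tensoring with $L_\alpha$ gives the claim. ∎

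## 4. The total space

**Proposition 5.** *Over $\overline{\mathbb Q}$, we have $\operatorname{End}(H^{\boxtimes N})=E$ in $D(\mathbb G_m^N)$ for every $N\ge1$.*

*Proof.* Put $C=M_c(\mathbb G_m,H\otimes\mathbb DH)$. Up to twist, this is the motive of the total space of the fibre square of the family, with Kummer coefficients.

Inversion on $\mathbb G_m$ takes $h(-\alpha_i,-\beta_i)$ to $h(\beta_i,\alpha_i)$. By Lemma 3(1), $C(-n)[-2n]$ is therefore the fibre at $1$ of $H(\alpha,\beta)*H(\beta,\alpha)$.

By Lemma 4(2), this convolution is built from twists and shifts of $\delta_1$ and of the $L_\chi$. Here we use that $L_\chi*L_{\chi'}=L_\chi\otimes M_c(\mathbb G_m,L_{\chi'-\chi})$. So $C$ is mixed Tate.

Duality and Künneth give
$$\operatorname{End}(H^{\boxtimes N})=\operatorname{Hom}\big(\mathbf 1,(C^\vee)^{\otimes N}\big).$$
The realization of $C^\vee$ is the derived endomorphism complex of a simple perverse sheaf. So the realization of $(C^\vee)^{\otimes N}$ lies in degrees $\ge0$ and has dimension one in degree $0$. By (F3), the Hom group has dimension at most one. It contains the identity, which is nonzero. ∎

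## 5. Periodic difference operators

Put $\Lambda=k[z^{\pm1}]$ and $u=z^n$, so that $\Lambda$ is free of rank $n$ over $k[u^{\pm1}]$. Let $Y_N$ be the variety of $k[u^{\pm1}]$-linear maps $P:\Lambda\to\Lambda$ such that, for all $i\in\mathbb Z$,

$$p_i:=P(z^i)=a_iz^i+\dots+b_iz^{i+N},\qquad a_ib_i\ne0,\qquad p_i(1)=1.$$

The functions $a_i,b_i$ depend only on $i \bmod n$. We also read the indices of $\alpha,\beta$ modulo $n$, and put

$$K_N=\prod_{i\bmod n}a_i^{\alpha_i}\,b_i^{-\beta_i}.$$

The space $Y_0$ is a point. A point of $Y_1$ has the form

$$p_i=\frac{z^{i+1}-w_iz^i}{1-w_i},\qquad w_i\ne0,1.\tag{3}$$

This identifies $(Y_1,K_1)$ with $((\mathbb G_m\setminus1)^n,K)$.

By division, $\Lambda/P\Lambda$ has basis $1,z,\dots,z^{N-1}$. The matrix of $u$ in this basis defines a morphism $\mu:Y_N\to GL_N$. For $N=1$ it is $\pi$.

Let $\widetilde Y_N$ parametrize a point $P\in Y_N$ together with a chain of $k[u^{\pm1}]$-modules
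$$\Lambda=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_N=P\Lambda$$
with one-dimensional quotients. The eigenvalues $t_j$ of $u$ on $\Lambda_{j-1}/\Lambda_j$ define a map $\tau:\widetilde Y_N\to T:=\mathbb G_m^N$.

**Proposition 6.** *There is an elementary object $I_N$ with $\tau_!K_N\cong H^{\boxtimes N}\otimes I_N$.*

*Proof.* Write $\Lambda_1=\ker\eta$ and $\eta_i=\eta(z^i)$, so that $\eta_{i+n}=t_1\eta_i$. Call $\eta$ *generic* if $\eta_i\ne0$ and $\eta_i\ne\eta_{i+1}$ for all $i$.

*The generic locus.* Here $\Lambda_1=P_1\Lambda$ for a unique $P_1\in Y_1$, given by (3) with $w_i=\eta_{i+1}/\eta_i$. Division gives a unique factorization $P=P_1P'$ with $P'\in Y_{N-1}$. This works in families and identifies the generic locus with $Y_1\times\widetilde Y_{N-1}$. Moreover,
$$a_i(P)=a_i(P_1)\,a_i(P'),\qquad b_i(P)=b_{i+N-1}(P_1)\,b_i(P').$$

So $K_N$ restricts to $K_1'\boxtimes K_{N-1}$, where $K_1'$ is $K_1$ with the $\beta_i$ cyclically permuted. By Lemma 4(1) and induction on $N$, the generic locus contributes $H^{\boxtimes N}\otimes I_N$.

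*The non-generic locus contributes zero.* Fix a geometric value of $(t_1,\dots,t_N)$ and a non-generic $[\eta_0:\dots:\eta_{n-1}]$. Let $F\subset\widetilde Y_N$ be the corresponding fibre. It suffices to show that $M_c(F,K_N)=0$.

We first choose a basis of $\Lambda_1$.

- If $\eta_i=0$, put $i^+=i$ and $q_i=z^i$.
- If $\eta_i\ne0$, let $i^+>i$ be the next index with $\eta_{i^+}\ne0$, and put $q_i=z^i-(\eta_i/\eta_{i^+})z^{i^+}$.

The $q_i$ form a basis of $\Lambda_1$, and $q_{i+n}=uq_i$. The lowest exponent in $q_i$ is $i$, the highest is $i^+$, and $i\mapsto i^+$ is a bijection of $\mathbb Z$.

We can arrange that $q_c(1)=0$ for some $c$, while keeping these properties. If no $\eta_i$ vanishes, choose $c$ with $\eta_c=\eta_{c+1}$. Otherwise choose $c$ with $\eta_c\ne0=\eta_{c+1}$, and replace $q_i$ by $q_i-q_i(1)z^{i+1}$ for every $i\equiv c \pmod n$. The extreme exponents do not change, since $c<c+1<c^+$.

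For $\lambda\in\mathbb G_m$, let $g_\lambda$ be the automorphism of $\Lambda_1$ that multiplies $q_i$ by $\lambda$ for $i\equiv c$ and fixes the other $q_i$. It commutes with $u$ and preserves evaluation at $z=1$.

The $q_j$ have distinct lowest exponents and distinct highest exponents. So $p_i$ is a combination of those $q_j$ with $i\le j$ and $j^+\le i+N$. Only $q_i$ contributes to $a_i$, and only the $q_j$ with $j^+=i+N$ contributes to $b_i$. Therefore
$$(P,\Lambda_1,\dots,\Lambda_N)\mapsto(g_\lambda P,\,g_\lambda\Lambda_1,\dots,g_\lambda\Lambda_N)$$
is an algebraic action of $\mathbb G_m$ on $F$. It multiplies $a_c$ and $b_{c^+-N}$ by $\lambda$, and fixes the other $a_i$ and $b_i$ (indices modulo $n$).

It follows that $F\cong\mathbb G_m\times\{a_c=1\}$, and that $K_N$ is an external product with first factor $L_{\alpha_c-\beta_{c^+-N}}$. This factor is nontrivial because $\alpha$ and $\beta$ are disjoint. By (2), $M_c(F,K_N)=0$. ∎

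## 6. Proof of Theorem D

We need one standard observation (compare [CG, Ch. 8]). Let $f_i:V_i\to S$, for $i=1,2$, be proper maps with $V_i$ smooth of pure dimension $e$. Suppose that $Z=V_1\times_SV_2$ has dimension at most $e$. Then

$$\text{realization is bijective on }\operatorname{Hom}(f_{1*}\mathbf 1,f_{2*}\mathbf 1).\tag{4}$$

Indeed, adjunction, base change and purity identify the realization map with $CH_e(Z)_E\to H^{BM}_{2e}(Z,E)$. Both groups have the $e$-dimensional components of $Z$ as a basis.

**Proposition 7.** *Put $s=N(N-1)/2$ and $Z_{N,t}=\{P\in Y_N:\mu(P)=t\cdot\mathrm{Id}\}$. There is a character $\theta$ of $S_N$ such that, for all $t\in\mathbb C^\times$, the $\theta$-isotypic part of $H_t^{\otimes N}$ satisfies*

$$(H_t^{\otimes N})^\theta\otimes I_N\cong M_c(Z_{N,t},K_N)(-s)[-2s].$$

*Proof.* Let $G=GL_N$, and let $\widetilde G$ be the smooth variety of pairs consisting of $g\in G$ and a complete $g$-stable flag. Put $G'=G\times_{T/S_N}T$. The group $S_N$ acts on $G'$ through $T$.

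The natural map $\nu:\widetilde G\to G'$ is a small resolution, and $\dim\widetilde G\times_G\widetilde G=\dim G$. The realization of $\nu_*\mathbf 1$ is thus a shift of the intersection complex of $G'$, which is canonically $S_N$-equivariant. By (4), the isomorphisms defining this equivariance lift uniquely to isomorphisms $\sigma^*\nu_*\mathbf 1\cong\nu_*\mathbf 1$ over $\overline{\mathbb Q}$. The lifts satisfy the cocycle condition, again by (4).

The reduced fibre of $G'$ over $(t,\dots,t)$ is $t\mathcal U$, where $\mathcal U$ is the unipotent variety. The group $S_N$ fixes this fibre pointwise, so it acts on $\mathcal S=\nu_*\mathbf 1|_{t\mathcal U}$. The realization is the Springer sheaf with its usual action. Its sign component is supported at $t\cdot\mathrm{Id}$, where it is the top cohomology of the flag variety [BM].

The Springer resolution is semismall, so (4) applies to it over any open subset of $t\mathcal U$. Hence the sign projector on $\mathcal S$ vanishes away from $t\cdot\mathrm{Id}$. At that point it cuts out a summand of the pure Tate motive of the flag variety. Consequently

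$$\mathcal S^{\rm sgn}\cong\delta_{t\cdot \mathrm{Id}}(-s)[-2s].\tag{5}$$

Now $\widetilde Y_N=Y_N\times_G\widetilde G$. Let $q$ and $\tau'$ be the projections of $Y_N\times_GG'$ to $G'$ and $T$. Proper base change and the projection formula give
$$\tau_!K_N\cong\tau'_!(K_N\otimes q^*\nu_*\mathbf 1).$$
This makes $\tau_!K_N$ equivariant under $S_N$. By (5), the sign component of its fibre at $(t,\dots,t)$ is $M_c(Z_{N,t},K_N)(-s)[-2s]$.

Proposition 6 gives a second equivariant structure, by permuting the factors of $H^{\boxtimes N}$. Both structures are defined over $\overline{\mathbb Q}$. By Proposition 5 and the invertibility of $I_N$, they differ by a scalar for each $\sigma\in S_N$. The cocycle conditions show that these scalars form a character. Taking the fibre at $(t,\dots,t)$ finishes the proof. ∎

Up to shift, $(H_t^{\otimes N})^\theta$ is either the $N$-th symmetric power or the $N$-th exterior power of $H_t[n-1]$. The alternative does not depend on $t$.

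**The case $N=n+1$.** The module $\Lambda/P\Lambda$ has dimension $n+1$ and is generated by $n$ elements over $k[u^{\pm1}]$. So $u$ cannot act on it as a scalar, and $Z_{n+1,t}$ is empty. For $t\ne1$ the symmetric power has nonzero realization. It is therefore the exterior power that vanishes:

$$\textstyle\bigwedge^{n+1}(H_t[n-1])=0\quad\text{for all }t\in\mathbb C^\times.\tag{6}$$

This proves Theorem D whenever $H_t$ is a Chow motive. It remains to show that $H_1\in\mathcal F$ in the exceptional case of Lemma 3(3).

**The case $N=n-1$, $t=1$.** We have $P\in Z_{n-1,1}$ exactly when $P$ has rank one on $\Lambda/(u-1)\Lambda$. Since $p_i(1)=1$, this means that all the $p_i$ are congruent modulo $z^n-1$. Equivalently,
$$p_i=\sum_{j=i}^{i+n-1}\xi_jz^j$$
for an $n$-periodic sequence $\xi$ defining a point of $\Sigma_n$. Then $a_i=\xi_i$ and $b_i=\xi_{i-1}$, so
$$M_c(Z_{n-1,1},K_{n-1})=J(\alpha_1-\beta_2,\dots,\alpha_n-\beta_1).$$
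This object is elementary. Comparing dimensions of realizations in Proposition 7 shows that

$$\textstyle\bigwedge^{n-1}(H_1[n-1])\text{ is elementary.}\tag{7}$$

**The exceptional fibre.** Tensor the triangle of Lemma 3(3) with $J^{-1}$, obtaining
$$W\to M\xrightarrow{f}\mathbf 1.$$
Here $M$ is a Chow motive whose realization has dimension $n-2$ and lies in degree $1$. The object $W$ is $H_1[n-1]$ tensored with an odd invertible object. By (6) and (7), $\operatorname{Sym}^{n+1}W=0$ and $\Delta:=\operatorname{Sym}^{n-1}W$ is elementary.

For $r\ge1$ there is a triangle

$$\operatorname{Sym}^rW\to\operatorname{Sym}^rM\xrightarrow{\partial}\operatorname{Sym}^{r-1}M,\tag{8}$$

where $\partial$ is the inclusion into $\operatorname{Sym}^{r-1}M\otimes M$ followed by $1\otimes f$. To see this, write $W^{\otimes r}$ as the total fibre of the cube $f^{\otimes r}$ and take $S_r$-invariants. Terms with at least two factors $\mathbf 1[-1]$ have no invariants.

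The object $\Delta$ is not a Chow motive. If it were, (8) would split for $r=n-1$ by (F1). Then $\Delta$ would be a summand of $\operatorname{Sym}^{n-1}M$, whose realization is zero. So $\Delta$ is an invertible Chow motive shifted by a nonzero integer.

Put $R=\operatorname{Sym}^nM$. For $r=n+1$ the map $\partial$ is an isomorphism, so $1\otimes f:R\otimes M\to R$ has a section. Thus $R\otimes W$ is a summand of $R\otimes M$. Iterating, $R\otimes W^{\otimes(n-1)}$ is a summand of $R\otimes M^{\otimes(n-1)}$.

Hence $R\otimes\Delta$ is a Chow motive. It is also a nontrivial shift of a Chow motive, so it vanishes by (F1). Since $\Delta$ is invertible, $R=0$. Therefore $M$ is finite-dimensional and $H_1\in\mathcal F$. This proves Theorem D. ∎

## 7. Hypersurfaces with one relation among the exponents

In this section $k=\mathbb C$.

**Theorem 8.** *Let $Z$ be the zero locus in a torus of a Laurent polynomial. Suppose that the space of affine relations among its exponent vectors has dimension at most one. Then $M_c(Z,\mathbf 1)\in\mathcal F$.*

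For elements $a_i=(\gamma_i,\chi_i)\in\mathbb Z\times\mathbb Q/\mathbb Z$, let $B(a_1,\dots,a_m)\in D(\mathbb G_m)$ be the $!$-image of $\prod y_i^{\chi_i}$ under the map $\prod y_i^{\gamma_i}:\Sigma_m\to\mathbb G_m$. It is symmetric in the $a_i$, and $B(a_1)=\delta_1$.

**Reduction.** Write the polynomial as $\sum_{i=0}^m c_ix^{v_i}$ and put $y_i=-(c_i/c_0)x^{v_i-v_0}$. Then $Z=y^{-1}(\Sigma_m)$. The image of $y$ is either all of $\mathbb G_m^m$ or a coset $\{\prod y_i^{\gamma_i}=t\}$ with $\gamma$ primitive.

Up to translation, $y$ is a projection of tori followed by an isogeny onto its image. Kummer objects on a subtorus extend to the whole torus. So $M_c(Z,\mathbf 1)$ is a sum of twists and shifts of objects $J(\chi)$ or $B(a_1,\dots,a_m)_t$. It suffices to show that all fibres of all $B(\mathbf a)$ lie in $\mathcal F$.

**A quotient category.** Let $\mathcal D\subset D(\mathbb G_m)$ consist of the objects $A$ with $M_c(\mathbb G_m,A\otimes L_\chi)\in\mathcal F$ for all $\chi$. It is thick and closed under convolution. It contains every $B(\mathbf a)$, by Lemma 2.

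Let $\mathcal N\subset\mathcal D$ be the thick subcategory generated by the $L_\chi\otimes M$ with $M\in\mathcal F$. It is a convolution ideal, because $L_\chi*A\cong L_\chi\otimes M_c(\mathbb G_m,A\otimes L_{-\chi})$. Its objects have all fibres in $\mathcal F$.

For $a=(\gamma,\chi)$, let $Q(a)$ be the $!$-image of $L_\chi$ under $y\mapsto y^\gamma$. If $\gamma\ne0$, it is a sum of Kummer objects. If $\gamma=0$, it is $\delta_1\otimes M_c(\mathbb G_m,L_\chi)$. Thus $Q(a)\in\mathcal N$ for $a\neq0$.

For $m\ge3$, separating the loci $y_1+y_2\ne0$ and $y_1+y_2=0$ gives a triangle

$$B(a_1,a_2)*B(a_1+a_2,a_3,\dots)\to B(a_1,\dots,a_m)\to\delta_{\pm1}*Q(a_1+a_2)*B(a_3,\dots).\tag{9}$$

If $a_1+a_2\ne0$, its first arrow is an isomorphism in $\mathcal D/\mathcal N$.

Let $\Pi$ be the set of isomorphism classes in $\mathcal D/\mathcal N$ of objects
$$I\otimes\delta_x*h(\alpha_1,\beta_1)*\cdots*h(\alpha_n,\beta_n),$$
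with $I$ elementary, $x\in\mathbb C^\times$, $n\ge0$ and $\alpha_i\ne\beta_i$. By Lemma 4(2), $\Pi$ is a group.

Note that $h(\alpha,\beta)=B((1,\alpha),(0,\beta-\alpha))$. For distinct $\alpha,\beta,\beta'$, apply (9) in two ways to $B((1,\alpha),(0,\beta-\alpha),(0,\beta'-\beta))$. In $\mathcal D/\mathcal N$ this gives
$$h(\alpha,\beta)*h(\beta,\beta')\cong J(\beta-\alpha,\beta'-\beta)\otimes h(\alpha,\beta').$$
By this identity and Lemma 4(2), every class in $\Pi$ has a representative with disjoint tuples.

Let $\mathcal G\subset\mathcal D$ be the preimage of the thick subcategory of $\mathcal D/\mathcal N$ generated by the $A\otimes M$, with $A\in\Pi$ and $M\in\mathcal F$. It is closed under convolution and contains every $Q(a)$. By Theorem D, all fibres of its objects lie in $\mathcal F$. By (9) and induction on $m$, Theorem 8 now follows from the next lemma.

**Lemma 9.** *$B(a,a')\in\mathcal G$ for all $a,a'$.*

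*Proof.* Up to translation, $B(a,a')$ is symmetric in $a$, $a'$ and $-a-a'$, by the symmetries of $\mathbb P^1\setminus\{0,1,\infty\}$. If one of these three is zero, use the triangle $B(a,0)\to Q(a)\to\delta_1$. So assume that none is zero.

Inversion on $\mathbb G_m$ preserves $\mathcal G$ and negates the integer components $\gamma,\gamma'$. We may therefore assume $\gamma\ge\gamma'\ge0$. If $\gamma=0$, Lemma 2 applies. In the remaining cases we show that $B(a,a')\in\Pi$.

Write $[\mathbf a]$ for the class of $B(\mathbf a)$ in the commutative monoid of isomorphism classes of $\mathcal D/\mathcal N$, taken modulo the group $\Pi$. Let $|\mathbf a|$ be the sum of the entries of $\mathbf a$. By (9),

$$[\mathbf a,\mathbf a']=[\mathbf a]\cdot[\,|\mathbf a|,\mathbf a']\quad\text{if all partial sums of }\mathbf a\text{ are nonzero.}\tag{10}$$

Below, $e$ denotes an element with integer component $1$, and $c$ a nonzero element with integer component $0$. We know that $[e,c]=1$ and $[c,\dots,c]=1$.

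*Step 1: $[e,\dots,e]=1$ for $d\geq 2$ equal entries.* This is the Gauss multiplication formula. We adapt Terasoma's geometric argument (see also [OY]). After tensoring with a Kummer object, we may assume $e=(1,0)$.

Let $\Gamma=\mathbb A^1\setminus\mu_d$, and view $\operatorname{Sym}^{d-1}\Gamma$ as a space of monic polynomials $f$. Interpolation gives an isomorphism
$$\operatorname{Sym}^{d-1}\Gamma\cong\Sigma_d,\qquad f\mapsto(\zeta f(\zeta)/d)_{\zeta\in\mu_d}.$$
Under it, $\prod y_\zeta$ is a constant times $\prod_{f(x)=0}(1-x^d)$.

Up to translation, $B(e,\dots,e)$ is therefore the $(d-1)$-st symmetric convolution power of $p_!\mathbf 1$, where $p:\Gamma\to\mathbb G_m$ is $x\mapsto1-x^d$. We have
$$p_!\mathbf 1=L_0\oplus\bigoplus_{j=1}^{d-1}h(0,j/d).$$

For $\rho\ne0$, the symmetric convolution square of $h(0,\rho)$ is zero. Indeed, it is the $!$-image of $f(1)^\rho$ along $f(0)$, on the space of monic quadratics with $(f(0),f(1))\in\mathbb G_m^2$, and (2) applies.

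Terms involving $L_0$ lie in $\mathcal N$. So modulo $\mathcal N$ the symmetric power is $h(0,\frac1d)*\cdots*h(0,\frac{d-1}d)$, which lies in $\Pi$.

*Step 2: $[a,c_0]=1$ if $a$ has integer component $d\ge1$ and $c_0\neq 0$ has integer component $0$.* Choose $e$ with $de=a$. Choose $c$ with $dc=c_0$ and with $c,2c,\dots,dc$ all nonzero.

Apply (10) to the tuple consisting of $d$ copies of $e$ and $d$ copies of $c$. Pairing each $e$ with a $c$ gives $[e+c,\dots,e+c]=1$. Merging all the $e$'s and all the $c$'s instead gives $[a,c_0]$.

*Step 3: $[a,a']=1$ if $\gamma,\gamma'\ge1$.* Expand $[e_1,\dots,e_d,c]$ in two ways. By Step 2,
$$[e_1+c,e_2,\dots,e_d]=[e_1,\dots,e_d].$$
With Step 1, this gives $[e_1,\dots,e_d]=1$ for arbitrary $e_i$. Write $a=|\mathbf e|$ and $a'=|\mathbf e'|$. Then
$$1=[\mathbf e,\mathbf e']=[\mathbf e]\,[\mathbf e']\,[a,a']=[a,a'].\qquad∎$$

## 8. Applications

**Proof of Theorem A.** Consider a complex projective hypersurface $X$, possibly singular, whose exponent vectors satisfy at most one linear relation up to scalars. This condition passes to subsets of the monomials. Stratifying $\mathbb P^m$ by tori and applying Theorem 8 gives $M_c(X,\mathbf 1)\in\mathcal F$.

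(1) The cases of degree $\le2$ or $m\le2$ are classical. In the other cases, first work over $\mathbb C$. The group of projective automorphisms of $X$ is finite [MM]. So the exponent vectors span $\mathbb Q^{m+1}$, since otherwise a nontrivial one-parameter subgroup of $PGL_{m+1}$ would preserve $X$. There is thus at most one relation, and $\mathfrak h(X)_E$ is finite-dimensional by (1) of §2.

Using powers of the hyperplane class, write $\mathfrak h(X)$ with $\mathbb Q$-coefficients as a sum of Tate motives and a primitive part. The primitive part has cohomology in a single degree, of dimension $b$ say. By (F2), its $(b+1)$-st exterior or symmetric power vanishes, according to the parity of $\dim X$.

This is the vanishing of an explicit cycle class with $\mathbb Q$-coefficients. It is unaffected by extending the coefficients or the ground field, so it holds in characteristic zero. In characteristic $p$, lift the equation to the Witt vectors of an algebraic closure, keeping the same monomials, and specialize [Fu, §20.3].

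(2) The exceptional divisors of $\widetilde X\to X_{5,1}$ are quadric surfaces. Hence $\mathfrak h(\widetilde X)_E$ lies in $\mathcal F$ and is finite-dimensional.

Nodes are rational singularities, so $h^{1,0}=h^{2,0}=0$. The even cohomology is therefore algebraic, and splits off with $\mathbb Q$-coefficients as a sum of Tate motives. The complement has cohomology only in degree $3$, so it is odd by (F2). ∎

**Proof of Theorem B.** We use Deligne's obstruction [De1, §7]. If a Hodge structure lies in the Tannakian category generated by abelian varieties, its Mumford–Tate Lie algebra has only the types $(-1,1)$, $(0,0)$ and $(1,-1)$.

Let $V\subset H^{d-2}_{\rm prim}(X_{d,\psi})$ be the part invariant under the diagonal symmetries of the pencil. It has rank $d-1$, and all its Hodge numbers are $1$. Its connected algebraic monodromy group is $Sp_{d-1}$ or $SO_{d-1}$ [BH, Kz2].

For very general $\psi$ this group lies in the Mumford–Tate group [De1, 7.5]. Its Lie algebra is a twist of $\operatorname{Sym}^2V$ or $\bigwedge^2V$, so it contains the type $(d-3,3-d)$. This violates the obstruction when $d\ge5$.

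For $\widetilde X$, Schoen [Sc] showed that $H^3$ has dimension two and type $(3,0)+(0,3)$. He also showed that its Galois representation is attached to a newform of weight $4$ and level $25$.

Suppose the motive were of abelian type. The types in $\operatorname{End}(H^3)$ are $(\pm3,\mp3)$ and $(0,0)$, so the Mumford–Tate group would be a torus. Hodge cycles on abelian varieties are absolutely Hodge [De2], so an open subgroup of the Galois group would act through this torus. The newform would then have complex multiplication [Ri], by an imaginary quadratic field unramified outside $5$. No such field exists. ∎

**Proof of Corollary C.** In each case $\mathfrak h(X)$ is a sum of Tate motives and an odd motive $M$. A numerically trivial cycle has zero component in the Tate part. Every cycle on an odd motive is smash-nilpotent [Ki, Prop. 6.1]. This proves (1).

For (2) we use the argument of Soulé, Geisser and Kahn. Let $\Phi\in\mathbb Q[x]$ be the characteristic polynomial of the $q$-power Frobenius $F$ on the cohomology of $M$. By (F2), which holds over any field, $\Phi(F)$ is nilpotent on $M$.

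On motivic cohomology of weight $j$, $F$ acts by $q^j$. Since $\dim X$ is odd, the Weil conjectures give $\Phi(q^j)\ne0$. So all rational motivic cohomology of $M$ vanishes. Only the Tate part remains, and the higher $K$-groups of a finite field are torsion. ∎
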